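\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsfonts,amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{se}[thm]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{Polyhedron Reconstruction and the Marked Length Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C24, 53C23, 20F67, 37D40, 46L55}
\keywords{\normalfont marked length spectrum, polyhedral complex, Busemann function, M\"obius map}

\begin{abstract} \noindent We prove that a compact, locally $\CAT(-1)$, piecewise hyperbolic complex without free faces, of any dimension, is determined by its marked length spectrum among all compact geodesically complete locally $\CAT(-1)$ spaces. In dimension two, this answers a question from the problem list of Burns and Matveev. We also prove a version without a group action, and a version for piecewise Euclidean complexes with hyperbolic fundamental group.
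\end{abstract}

\maketitle

\section{Introduction}

This paper is about recovering a singular space from data at infinity. The best known question of this kind asks whether a negatively curved space is determined by the lengths of its closed geodesics, labelled by their homotopy classes. For graphs, Cornelissen and Marcolli \cite{CM} approached reconstruction through quantum statistical mechanics. Their idea is to keep the Busemann functions, in the form of a time evolution on the boundary algebra. The equilibrium state is then a Patterson--Sullivan measure, measure rigidity makes the boundary map M\"obius, and a M\"obius map gives back the graph. Only the last step is special to dimension one: it uses that three ends of a tree single out a vertex. We carry out this step for polyhedra of every dimension, and deduce their marked length spectrum rigidity.

\begin{se}
We begin with the spaces. Let $\kappa\in\{-1,0\}$. By a \emph{$\kappa$-space} we mean a proper, Gromov hyperbolic $\CAT(\kappa)$ space $X$ whose boundary $\partial X$ has at least three points, and which is \emph{geodesically complete}: every geodesic segment is contained in a line. Geodesics have unit speed.

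We call a $\kappa$-space \emph{polyhedral} if it is a locally finite complex of geodesic simplices of constant curvature $\kappa$. The maximal simplices may have different dimensions. For the universal cover of a finite complex, geodesic completeness means that there are no free faces \cite[II.5.10]{BH}. Examples with $\kappa=-1$ include branching trees without leaves, Fuchsian buildings, and the universal covers of hyperbolic cone manifolds that satisfy the link condition, such as those of Gromov and Thurston.
\end{se}

\begin{se}
Next come the data at infinity. Choose a base point $o\in X$. For $\xi\in\partial X$, let $b_\xi=b^X_\xi$ be the Busemann function that vanishes at $o$ and decreases towards $\xi$. It is convex and $1$-Lipschitz, and $b_\xi(x)$ is continuous in $(\xi,x)$. For $\xi\neq\eta$, put
$$ m(\xi,\eta)=m^X(\xi,\eta):=\min_{x\in X}\,\bigl(b_\xi(x)+b_\eta(x)\bigr). $$
The minimum is attained at every point of a line with ends $\xi$ and $\eta$. Lines whose ends are near $\xi$ and $\eta$ meet a common compact set, so $m$ is continuous. The \emph{cross ratio} of four distinct boundary points is
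$$ m(\xi,\eta)+m(\xi',\eta')-m(\xi,\eta')-m(\xi',\eta). $$
It does not depend on $o$. A homeomorphism of boundaries is \emph{M\"obius} if it preserves cross ratios.
\end{se}

\begin{se}
Finally, let a group $\Gamma$ act \emph{geometrically} on $X$, that is, properly and cocompactly by isometries. The \emph{marked length spectrum} is the function $\ell_X(\gamma)=\min_x d(x,\gamma x)$ on $\Gamma$. The boundary algebra $C(\partial X)\rtimes\Gamma$ is generated by $C(\partial X)$ and unitaries $\mu_\gamma$ with $\mu_\gamma f\mu_\gamma^{-1}=f\circ\gamma^{-1}$. As in \cite{CM}, it has a \emph{time evolution}
$$ \sigma^X_t\bigl(f(\xi)\mu_\gamma\bigr)=e^{-it\,b_\xi(\gamma o)}f(\xi)\mu_\gamma . $$
For $\kappa=-1$, we write $\delta_X$ for the critical exponent and $\nu_X$ for the Patterson--Sullivan measure seen from $o$. This measure defines a KMS state at inverse temperature $\delta_X$.

If $\Gamma$ also acts geometrically on $Y$, we identify both $\partial X$ and $\partial Y$ with the boundary $\Lambda$ of the hyperbolic group $\Gamma$.
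\end{se}

\begin{thm}\label{m}
Let $\Gamma$ act geometrically on two $(-1)$-spaces $X$ and $Y$, and assume that $X$ is polyhedral. The following conditions are equivalent:
\begin{enumerate}
\item[\textup{(a)}] there is a $\Gamma$-equivariant isometry from $X$ onto $Y$;
\item[\textup{(b)}] $\ell_X=\ell_Y$;
\item[\textup{(c)}] the identification of $\partial X$ with $\partial Y$ is M\"obius;
\item[\textup{(d)}] there is $\varphi\in C(\Lambda,\R)$ with $\sigma^Y_t=\mathrm{Ad}(e^{it\varphi})\circ\sigma^X_t$ for all $t$;
\item[\textup{(e)}] $\delta_X=\delta_Y$, and $\nu_X$ and $\nu_Y$ are not mutually singular.
\end{enumerate}
\end{thm}

What is new is that the other conditions imply (a). No cell structure or smoothness is assumed on $Y$.

Burns and Matveev \cite[\S 5.1]{BM} record the question whether the marked length spectrum determines a locally $\CAT(-1)$, piecewise hyperbolic metric on a two-dimensional complex. The answer is yes.

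\begin{cor}\label{cor}
Let $K$ be a finite connected simplicial complex with a piecewise hyperbolic, locally $\CAT(-1)$ metric $d$. Assume that $K$ is two-dimensional with every edge in at least two triangles, or that $K$ is a closed manifold of dimension at least two. If $d'$ is any locally $\CAT(-1)$ length metric on the topological space $K$ with the same marked length spectrum as $d$, then there is an isometry $(K,d)\to(K,d')$ homotopic to the identity.
\end{cor}

Marked length spectrum rigidity was known for graphs \cite{CuMo}, for negatively curved surfaces \cite{Otal} \cite{Croke}, also with cone points \cite{HP}, and when one of the spaces is a rank one symmetric space \cite{B96}. For branched complexes, the closest results we know are those of Constantine and Lafont \cite{CL} and of Wu \cite{Wu}. The former treat quotients of Fuchsian buildings, under a condition at the vertices and within certain classes of piecewise Riemannian metrics. The latter treats surfaces glued along closed geodesics.

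If both spaces are polyhedral, no group is needed.

\begin{thm}\label{mm}
Every M\"obius homeomorphism between the boundaries of two polyhedral $(-1)$-spaces is induced by an isometry between the spaces.
\end{thm}

For general $(-1)$-spaces, Biswas \cite{Bi1} obtained an extension that preserves distances up to an additive error $\log 2$. Our last theorem is the Euclidean counterpart of the first.

\begin{thm}\label{mmm}
Let $\Gamma$ act geometrically on two $0$-spaces $X$ and $Y$, and assume that $X$ is polyhedral. If $\ell_X=\ell_Y$, then there is a $\Gamma$-equivariant isometry from $X$ onto $Y$.
\end{thm}

For flat surfaces with cone points, compare \cite{BL} and \cite{Co}. The theorem applies to the $\CAT(0)$ metric of a hyperbolic cube complex without free faces; the combinatorial metric is treated in \cite{BF}.

\begin{remark}
The proofs use a construction of Biswas \cite{Bi1} \cite{Bi2}. A M\"obius map gives a distance $D(x,y)$ between points of $X$ and points of $Y$, and one sends $x$ to the nearest point of $Y$. The basic properties of $D$ in \ref{D} and this ``circumcenter map'' are due to him. So is the idea of controlling the map by comparing the convexity of Busemann functions on the two sides, which he does for manifolds with a lower curvature bound.

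A branched complex has no such bound, and our contribution is to do without it. At each branching, one can choose to continue a geodesic so that it meets no singular curvature on a prescribed side (Lemma \ref{flat}). The boundary points at which $D$ is attained leave us free to make this choice (Lemma \ref{max}).
\end{remark}

\section{Proof of Theorem \ref{m}}

The implications are proved in the paragraphs shown below.
$$
\xymatrix@C=3.5em{
\text{(d)} \ar[rr]^{\text{\ref{time}}} & & \text{(b)} \ar[d]^{\text{\ref{len}}} \\
\text{(a)} \ar[u]^{\text{\ref{time}}} \ar[r]^{\text{\ref{meas}}} & \text{(e)} \ar[r]^{\text{\ref{meas}}} & \text{(c)} \ar@/^1.5pc/[ll]^{\text{\ref{end}}}
}
$$
The first three paragraphs contain known arguments. Paragraph \ref{len}, and everything from \ref{ang} to \ref{max}, holds for both values of $\kappa$.

An element $\gamma\in\Gamma$ of infinite order has an axis, and attracting and repelling fixed points $\gamma^\pm\in\Lambda$. We use the standard fact that the pairs $(\gamma^+,\gamma^-)$ are dense in $\Lambda\times\Lambda$.

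\begin{se}[Time evolutions]\label{time}
Replacing $o$ by $o'$ composes $\sigma^X_t$ with $\mathrm{Ad}(e^{it\varphi})$, where $\varphi(\xi)=b_\xi(o')$. Hence (a) implies (d). Condition (d) says that
$$ b^X_\xi(\gamma o_X)-b^Y_\xi(\gamma o_Y)=\varphi(\xi)-\varphi(\gamma^{-1}\xi). $$
For $\gamma$ of infinite order and $\xi=\gamma^+$, this reads $\ell_Y(\gamma)-\ell_X(\gamma)=0$. Elements of finite order have length zero in both spaces. Hence (d) implies (b).
\end{se}

\begin{se}[From lengths to cross ratios]\label{len}
This argument goes back to Otal \cite{Otal2}. Define a cocycle $c^X$ by $b_{\gamma\xi}(\gamma x)=b_\xi(x)+c^X(\gamma,\xi)$. Then
\begin{equation}\label{coc}
m^X(\gamma\xi,\gamma\eta)=m^X(\xi,\eta)+c^X(\gamma,\xi)+c^X(\gamma,\eta),\qquad c^X(\gamma,\gamma^\pm)=\mp\ell_X(\gamma).
\end{equation}
Put $c=c^Y-c^X$ and $\Phi=m^Y-m^X$, and assume (b). Then $c(\gamma,\gamma^\pm)=0$, and therefore
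$$ c(\gamma,\xi)=\Phi(\gamma\xi,\gamma^-)-\Phi(\xi,\gamma^-)\qquad(\xi\neq\gamma^-). $$
Take $\gamma_1,\gamma_2$ of infinite order with four distinct fixed points. For large $n$, the element $\gamma_1^n\gamma_2^n$ has infinite order, and its attracting fixed point $\zeta_n$ satisfies $\zeta_n\to\gamma_1^+$ and $\zeta_n':=\gamma_2^n\zeta_n\to\gamma_2^+$. The cocycle identity gives
$$ 0=c(\gamma_1^n,\zeta_n')+c(\gamma_2^n,\zeta_n)=\Phi(\zeta_n,\gamma_1^-)-\Phi(\zeta_n',\gamma_1^-)+\Phi(\zeta_n',\gamma_2^-)-\Phi(\zeta_n,\gamma_2^-). $$
In the limit, the two cross ratios agree on $(\gamma_1^+,\gamma_2^+,\gamma_1^-,\gamma_2^-)$. Such quadruples are dense, so (b) implies (c).
\end{se}

\begin{se}[Equilibrium measures]\label{meas}
The class of $\nu_X$ does not depend on $o$, so (a) implies (e). For the next implication, we follow Sullivan's argument, as in \cite{HP}. The measure $\nu_X$ is non-atomic, ergodic and of full support, and $e^{-\delta_X m^X}\nu_X\otimes\nu_X$ is an invariant ergodic measure on pairs of distinct points \cite{B95} \cite{Ro}. The same holds for $Y$. Under (e), we thus have $\nu_Y=e^g\nu_X$ for a measurable function $g$, and the two invariant measures on pairs are proportional. This means that
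$$ \delta_X\Phi(\xi,\eta)=g(\xi)+g(\eta)+\text{constant} $$
almost everywhere. So the cross ratios agree almost everywhere, and by continuity everywhere. Hence (e) implies (c).
\end{se}

\begin{se}[Angles and Busemann functions]\label{ang}
We now prepare the proof that (c) implies (a). Two boundary points of a $\kappa$-space are \emph{opposite at $x$} if they are the ends of a line through $x$. Every boundary point has an opposite at every $x$, and in general it has many.

Let $\alpha$ be a line with $\alpha(0)=x$. We write $\angle(\xi,\alpha^+)$ and $\angle(\xi,\alpha^-)$ for the angles at $x$ between the ray to $\xi$ and the forward and backward halves of $\alpha$. They are continuous in $\xi$ \cite[II.9.2]{BH}. Their sum is at least $\pi$, so
\begin{equation}\label{cos}
\cos\angle(\xi,\alpha^+)+\cos\angle(\xi,\alpha^-)\le0 .
\end{equation}
In the model plane of curvature $\kappa$, a Busemann function is given in polar coordinates by
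$$ \beta(s,\theta)=\log(\cosh s-\cos\theta\sinh s)\quad(\kappa=-1),\qquad \beta(s,\theta)=-s\cos\theta\quad(\kappa=0). $$
For $s\ge0$ and $\theta=\angle(\xi,\alpha^+)$, comparison with the model plane gives
\begin{equation}\label{low}
b_\xi(\alpha(s))-b_\xi(x)\ge\beta(s,\theta)\ge-s\cos\theta .
\end{equation}
By the first variation formula \cite[II.3.6]{BH}, the right derivative of $b_\xi\circ\alpha$ at $0$ is $-\cos\theta$.
\end{se}

\begin{lem}\label{opp}
Let $\alpha$ be a line in a $\kappa$-space, $x=\alpha(0)$, and let $\eta$ be a boundary point. There is a point $\xi$ opposite to $\eta$ at $x$ with $\angle(\xi,\alpha^+)=\pi-\angle(\eta,\alpha^+)$.
\end{lem}

\begin{proof}
For $s>0$, choose $\xi_s$ opposite to $\eta$ at $\alpha(s)$. The function $b_\eta+b_{\xi_s}$ is minimal at $\alpha(s)$, so \eqref{low} gives $\cos\angle(\eta,\alpha^+)+\cos\angle(\xi_s,\alpha^+)\ge0$. Along a sequence $s\to0$, the lines through $\alpha(s)$ with ends $\eta$ and $\xi_s$ converge to a line through $x$, with ends $\eta$ and $\xi$, say. Then $\angle(\eta,\alpha^+)+\angle(\xi,\alpha^+)\le\pi$. The reverse inequality is the triangle inequality for angles.
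\end{proof}

In a polyhedral space, we can choose $\xi$ so that the first inequality in \eqref{low} is sharp to second order. This is the only place where the cell structure is used.

\begin{lem}\label{flat}
If the space is polyhedral, the point $\xi$ in Lemma \ref{opp} can be chosen so that, with $\theta=\angle(\xi,\alpha^+)$,
$$ b_\xi(\alpha(s))-b_\xi(x)\le\beta(s,\theta)+o(s^2)\qquad(s\downarrow0). $$
\end{lem}

\begin{proof}
The angle $\theta=\pi-\angle(\eta,\alpha^+)$ is prescribed. If $\theta=\pi$, then $\beta(s,\theta)=s$ and any choice works. If $\theta=0$, take $\xi=\alpha(+\infty)$. So let $0<\theta<\pi$.

Call a triangle \emph{flat} if its convex hull is isometric to its solid comparison triangle in the model plane. By Alexandrov's flat triangle lemma, this holds as soon as one angle equals the corresponding comparison angle \cite[II.2.9--2.10]{BH}. Every point $q$ has a ball $B(q,\varepsilon)$ that is isometric to a ball about the apex of a cone of curvature $\kappa$ \cite[I.7.16]{BH}. Hence all triangles in this ball with a vertex at $q$ are flat.

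Call a segment $[x,q]$ \emph{good} if it makes the angle $\pi$ with the ray to $\eta$, makes the angle $\theta$ with $\alpha^+$, and the triangle $(x,\alpha(s),q)$ is flat for some $s>0$. The triangle is then flat for all smaller $s$, and initial parts of good segments are good. By Lemma \ref{opp} and the cone property at $x$, good segments exist.

We claim the following: \emph{if all proper initial parts of $[x,q]$ are good, then $[x,q]$ extends to a strictly longer good segment.} Take a cone ball $B(q,\varepsilon)$ with $\varepsilon<d(x,q)$. Let $q_1$ and $q_2$ be the points of $[x,q]$ at distances $\varepsilon/2$ and $\varepsilon/4$ from $q$. There is a non-degenerate flat triangle $\Delta_1=(x,\alpha(s_0),q_2)$. Inside it, choose a short segment $[q_1,w]\subset B(q,\varepsilon)$ perpendicular to $[x,q_2]$. By Lemma \ref{opp} at $q$, we can extend $[x,q]$ by a length $\varepsilon/2$ to a point $q_3$ such that
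$$ \angle_q(q_1,w)+\angle_q(w,q_3)=\pi . $$
The triangles $\Delta_2=(q_1,w,q)$ and $\Delta_3=(w,q,q_3)$ are flat, and $\Delta_2$ has a right angle at $q_1$.

Draw $\Delta_1$ in a model half-plane, with $[x,q_2]$ on the boundary line, and mark $q$ and $q_3$ further along that line. We indicate points of the drawing by bars. The triangles $(\bar q_1,\bar w,\bar q)$ and $(\bar w,\bar q,\bar q_3)$ are congruent to $\Delta_2$ and $\Delta_3$, since in each case two sides and the enclosed angle agree. For small $s$, the segment from $\bar\alpha(s)$ to $\bar q_3$ meets first $[\bar q_1,\bar w]$ and then $[\bar q,\bar w]$. It is thereby cut into three pieces, one in each of the three triangles. Carrying the pieces back to the space gives a path from $\alpha(s)$ to $q_3$, so
$$ d(\alpha(s),q_3)\le d(\bar\alpha(s),\bar q_3). $$
Thus the comparison angle of $(x,\alpha(s),q_3)$ at $x$ is at most $\theta$. It is also at least the true angle $\theta$. So this triangle is flat, which proves the claim.

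By the claim, completeness and Zorn's lemma, there is a ray $\rho$ from $x$ all of whose initial segments are good. Let $\xi$ be its end. For fixed $T$ and small $s$, the law of cosines gives
$$ b_\xi(\alpha(s))-b_\xi(x)\le d(\alpha(s),\rho(T))-T=-s\cos\theta+\tfrac12 k(T)s^2\sin^2\theta+O(s^3), $$
where $k(T)=\coth T$ if $\kappa=-1$, and $k(T)=1/T$ if $\kappa=0$. The function $\beta$ has the same expansion with $|\kappa|$ in place of $k(T)$. Since $k(T)\to|\kappa|$ as $T\to\infty$, the lemma follows.
\end{proof}

\begin{se}[A distance between the two spaces]\label{D}
Let $X$ and $Y$ be $\kappa$-spaces whose boundaries are identified, by a M\"obius map, with one space $\Lambda$. Put $\Phi=m^Y-m^X$ as before. For distinct $\xi,\eta,\zeta$, the number
$$ \varphi(\xi)=\tfrac12\bigl(\Phi(\xi,\eta)+\Phi(\xi,\zeta)-\Phi(\eta,\zeta)\bigr) $$
does not depend on $\eta$ and $\zeta$. The function $\varphi$ is continuous, and $\Phi(\xi,\eta)=\varphi(\xi)+\varphi(\eta)$. From now on we replace $b^Y_\xi$ by $b^Y_\xi-\varphi(\xi)$, so that $m^X=m^Y=m$. For $x\in X$ and $y\in Y$, define
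$$ h_{x,y}(\xi)=b^Y_\xi(y)-b^X_\xi(x),\qquad D(x,y)=\max_{\xi\in\Lambda}h_{x,y}(\xi). $$
Writing $h=h_{x,y}$, we have
\begin{equation}\label{sum}
h(\xi)+h(\eta)=\bigl(b^Y_\xi(y)+b^Y_\eta(y)-m(\xi,\eta)\bigr)-\bigl(b^X_\xi(x)+b^X_\eta(x)-m(\xi,\eta)\bigr).
\end{equation}
This is $\le0$ if $\xi$ and $\eta$ are opposite at $y$, and $\ge0$ if they are opposite at $x$. Apply the first fact at a maximum of $h$, and the second at a minimum. We find that $\min h=-\max h$. Hence $D=\max|h|$, and the definition of $D$ is symmetric in the two spaces. If $\Lambda_\pm$ denotes the compact set where $h=\pm D(x,y)$, the same two facts show:
\begin{enumerate}
\item[(i)] every point opposite at $y$ to a point of $\Lambda_+$ lies in $\Lambda_-$;
\item[(ii)] every point opposite at $x$ to a point of $\Lambda_-$ lies in $\Lambda_+$.
\end{enumerate}
In any $\kappa$-space, extending a segment to a line shows that
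\begin{equation}\label{dist}
d(y,y')=\max_\xi\,\bigl(b_\xi(y)-b_\xi(y')\bigr).
\end{equation}
So $D$ is $1$-Lipschitz in each variable, and $d(y,y')\le D(x,y)+D(x,y')$. In particular, the minimum
$$ r(x)=\min_{y\in Y}D(x,y) $$
exists, and $r$ is $1$-Lipschitz.

Suppose that $\Gamma$ acts on both spaces, compatibly with the identification of the boundaries. Applying \eqref{coc} to three boundary points shows that $m$ determines the cocycle. So $c^X=c^Y$ in the present normalization. It follows that $\ell_X=\ell_Y$ and $h_{\gamma x,\gamma y}(\gamma\xi)=h_{x,y}(\xi)$. Thus $D$ and $r$ are $\Gamma$-invariant.
\end{se}

\begin{lem}\label{max}
In the setting of \ref{D}, assume that $X$ is polyhedral. Let $\alpha$ be a line in $X$ and $\omega$ a line in $Y$. Let $\tau$ and $\lambda$ be smooth real functions near $0$, with $\tau$ non-decreasing and $\tau(0)=\lambda(0)=0$. Suppose that
$$ F(s)=D\bigl(\alpha(s),\omega(\tau(s))\bigr)+\lambda(s) $$
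has a local maximum at $0$. Then there are $\theta,\psi\in[0,\pi]$ such that
\begin{gather}
\cos\theta-\tau'(0)\cos\psi+\lambda'(0)=0,\label{first}\\
\beta(\tau(s),\psi)+\lambda(s)\le\beta(s,\theta)+o(s^2)\qquad(s\downarrow0).\label{second}
\end{gather}
\end{lem}

\begin{proof}
Put $x=\alpha(0)$, $y=\omega(0)$ and $v=\tau'(0)\ge0$. We choose three boundary points in turn.

First, let $\xi_0\in\Lambda_+$ minimize $\cos\angle(\,\cdot\,,\omega^-)$ on $\Lambda_+$. Next, by Lemma \ref{opp}, choose $\eta$ opposite to $\xi_0$ at $y$ with
$$ \cos\angle(\eta,\omega^-)=-\cos\angle(\xi_0,\omega^-). $$
Then $\eta\in\Lambda_-$ by (i). Finally, choose $\xi$ opposite to $\eta$ at $x$ as in Lemma \ref{flat}, so that in particular
$$ \cos\angle(\xi,\alpha^+)=-\cos\angle(\eta,\alpha^+). $$
Then $\xi\in\Lambda_+$ by (ii).

We have $D\ge h(\xi)$ and $D\ge-h(\eta)$ on $X\times Y$, with equality at $(x,y)$. Differentiate the first bound in the forward direction and the second in the backward direction. Since $F$ has a local maximum, we get
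\begin{align*}
S_1&:=\cos\angle(\xi,\alpha^+)-v\cos\angle(\xi,\omega^+)+\lambda'(0)\le0,\\
S_2&:=-\cos\angle(\eta,\alpha^-)+v\cos\angle(\eta,\omega^-)-\lambda'(0)\le0.
\end{align*}
On the other hand, our choices give
$$ S_1+S_2=-\bigl(\cos\angle(\eta,\alpha^+)+\cos\angle(\eta,\alpha^-)\bigr)-v\bigl(\cos\angle(\xi,\omega^+)+\cos\angle(\xi_0,\omega^-)\bigr). $$
By the choice of $\xi_0$, we have $\cos\angle(\xi_0,\omega^-)\le\cos\angle(\xi,\omega^-)$. So \eqref{cos} shows that $S_1+S_2\ge0$. Hence $S_1=0$, which is \eqref{first} for $\theta=\angle(\xi,\alpha^+)$ and $\psi=\angle(\xi,\omega^+)$.

Now use $D\ge h(\xi)$ once more, with \eqref{low} in $Y$ and Lemma \ref{flat} in $X$. For $s\downarrow0$, this gives
$$ 0\ge F(s)-F(0)\ge\beta(\tau(s),\psi)-\beta(s,\theta)+\lambda(s)-o(s^2), $$
which is \eqref{second}.
\end{proof}

\begin{se}[Weighted sums of points]
For the rest of this section, $\kappa=-1$. Put $E(\tau)=(\cosh\tau,\sinh\tau)\in\R^2$. Given points $q_\pm=\omega(\tau_\pm)$ on a line $\omega$ and weights $w_\pm>0$, we can write
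$$ w_-E(\tau_-)+w_+E(\tau_+)=N\,E(\tau) $$
with $N>0$. We set $[w_-q_-+w_+q_+]:=\omega(\tau)$, which is a point of the segment from $q_-$ to $q_+$, and
$$ \|w_-q_-+w_+q_+\|:=N=\bigl(w_-^2+w_+^2+2w_-w_+\cosh d(q_-,q_+)\bigr)^{1/2}. $$
Both depend only on the points and the weights, and they do so continuously. Equal weights give the midpoint.
\end{se}

\begin{lem}\label{conv}
In the setting of \ref{D}, assume that $\kappa=-1$ and that $X$ is polyhedral. Let $x_\pm\in X$, $y_\pm\in Y$ and $w_\pm>0$, and put $a_\pm=e^{-D(x_\pm,y_\pm)}$. Then
$$ D\bigl([w_-x_-+w_+x_+],[w_-a_-y_-+w_+a_+y_+]\bigr)\le\log\frac{\|w_-x_-+w_+x_+\|}{\|w_-a_-y_-+w_+a_+y_+\|}. $$
\end{lem}

\begin{proof}
By continuity, we may assume that $x_-\neq x_+$. Choose lines with $x_\pm=\alpha(\pm t)$ and $y_\pm=\omega(\tau_\pm)$, where $t>0$ and $\tau_-\le\tau_+$. Fix $k>1$, and define smooth functions $\lambda$ and $\tau$ on $[-t,t]$ by
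$$ e^{\lambda(s)}E(\tau(s))=V(s):=\frac{\sinh k(t-s)}{\sinh 2kt}\,a_-E(\tau_-)+\frac{\sinh k(t+s)}{\sinh 2kt}\,a_+E(\tau_+). $$
Then $\tau$ is non-decreasing and $V''=k^2V$. The function $F(s)=D(\alpha(s),\omega(\tau(s)))+\lambda(s)$ vanishes at $s=\pm t$.

Suppose that $F$ has a local maximum at an interior point $s_0$. Apply Lemma \ref{max} after moving the origins of $s$, $\tau$ and $\lambda$ to their values at $s_0$. The function
$$ R(s)=\exp\Bigl(\beta\bigl(\tau(s_0+s)-\tau(s_0),\psi\bigr)+\lambda(s_0+s)-\lambda(s_0)\Bigr) $$
is a linear form evaluated at $V(s_0+s)$, so $R''=k^2R$. We have $R(0)=1$, and $R'(0)=-\cos\theta$ by \eqref{first}. Hence
$$ R(s)-e^{\beta(s,\theta)}=\tfrac12(k^2-1)s^2+O(s^3), $$
which contradicts \eqref{second}. So $F\le0$ on $[-t,t]$. By continuity, this also holds for $k=1$.

Scale the weights so that $\|w_-x_-+w_+x_+\|=1$. Then $w_\pm=\sinh(t\pm s)/\sinh 2t$, where $\alpha(s)=[w_-x_-+w_+x_+]$. The assertion is now the inequality $F(s)\le0$ for $k=1$.
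\end{proof}

\begin{se}[The circumcenter map]\label{circ}
We keep the assumptions of Lemma \ref{conv}. Apply it with $x_-=x_+=x$, equal weights, and two minimizers $y_\pm$ of $D(x,\cdot)$. It gives $r(x)\le r(x)-\log\cosh\frac12d(y_-,y_+)$. So the minimizer is unique, and we call it $p(x)$. The map $p\colon X\to Y$ is locally bounded and has a closed graph, so it is continuous.

Now let $x$ be the midpoint of two points $x_\pm$ at distance $2t$. Put $a_\pm=e^{-r(x_\pm)}$ and
$$ N=\|a_-p(x_-)+a_+p(x_+)\|. $$
With $w_\pm=1$ and $y_\pm=p(x_\pm)$, Lemma \ref{conv} gives
\begin{equation}\label{A}
r(x)\le\log\frac{2\cosh t}{N}.
\end{equation}
Since $N^2\ge4a_-a_+\cosh^2\frac12d(p(x_-),p(x_+))$, it follows that
\begin{equation}\label{key}
\log\cosh\frac{d(p(x_-),p(x_+))}{2}\le\log\cosh t+\frac{r(x_-)+r(x_+)}{2}-r(x).
\end{equation}

We will also need the following observation: \emph{if $r$ is bounded and $p$ preserves distances, then $p$ is onto and induces the given identification of the boundaries.} Indeed, $b^Y_\xi\circ p-b^X_\xi$ is bounded. So $p$ maps a ray with end $\xi$ to a ray along which $b^Y_\xi\to-\infty$. This ray must end at $\xi$, because $b^Y_\xi\ge m(\xi,\eta)-b^Y_\eta$ for all $\eta\neq\xi$. A line in $Y$ is determined by its ends, so every line of $Y$ lies in the image of $p$. These lines cover $Y$.
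\end{se}

\begin{se}[Summing along a closed geodesic]\label{end}
Assume (c). By \ref{D}, we have $\ell_X=\ell_Y$, the function $r$ is $\Gamma$-invariant and hence bounded, and $p$ is equivariant.

Let $\alpha$ be the axis of an element $\gamma$ of length $\ell>0$. Fix $s\in\R$ and $n\ge1$, and put
$$ t=\ell/n,\qquad x_j=\alpha(s+jt),\qquad d_j=d(p(x_{j-1}),p(x_{j+1})). $$
The sequences $r(x_j)$ and $d_j$ have period $n$. When we sum \eqref{key} over a period, the terms with $r$ cancel, and we are left with
$$ \frac1n\sum_{j=1}^n\log\cosh\frac{d_j}2\le\log\cosh t . $$
The points $p(x_0),p(x_2),\dots,p(x_{2n})$ form a chain from a point to its image under $\gamma^2$, and so do $p(x_1),p(x_3),\dots,p(x_{2n+1})$. Each chain has length at least $\ell_Y(\gamma^2)=2\ell$. Hence $d_1+\dots+d_{2n}\ge4\ell$, which says that the mean of the numbers $d_j/2$ is at least $t$. Since $\log\cosh$ is strictly convex and increasing on $[0,\infty)$, all $d_j$ are equal to $2t$.

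This holds for all $s$ and $n$, so the continuous map $p\circ\alpha$ is $1$-Lipschitz. It cannot shorten any interval, because $d(p(\alpha(s)),p(\alpha(s+j\ell)))\ge\ell_Y(\gamma^j)=j\ell$ for all $j\ge1$. So $p$ preserves distances on every axis.

Any two points of $X$ lie on a line. In a $\CAT(-1)$ space, a line depends continuously on its ends, so every line is a limit of axes. Hence $p$ preserves all distances, and it is onto by \ref{circ}. This proves that (c) implies (a), and with it Theorem \ref{m}. \hfill$\Box$
\end{se}

\begin{se}[Proof of Corollary \ref{cor}]
Let $X$ and $Y$ be the universal covers for $d$ and $d'$. They are proper $\CAT(-1)$ spaces with geometric actions of $\pi_1(K)$. The local homology of $K$ is non-zero at every point. This is clear for a manifold. In the other case, each link is a finite graph with all degrees at least two, so it contains a cycle.

Suppose that a segment $[y',y]$ in $Y$ cannot be extended beyond $y$. Then geodesic contraction towards $y'$ preserves $Y\setminus\{y\}$. So this set is contractible and $H_*(Y,Y\setminus\{y\})=0$, which is impossible. Hence $Y$ is geodesically complete, and so is $X$. Neither space is a line, so both are $(-1)$-spaces. Theorem \ref{m} gives an isometry of the quotients that induces the identity on the fundamental group. It is homotopic to the identity, since $K$ is aspherical. \hfill$\Box$
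\end{se}

\section{Proof of Theorem \ref{mm}}

We identify the two boundaries by the given M\"obius map, and use the notation of \ref{D} and \ref{circ}.

\begin{se}[A uniform bound]
Let $x$ lie on a line with ends $\eta_\pm$. On the line of $Y$ with the same ends, choose $y$ such that $h=h_{x,y}$ vanishes at $\eta_+$. By \eqref{sum}, it also vanishes at $\eta_-$, and for any other $\xi$ and either sign,
$$ h(\xi)\le b^Y_\xi(y)+b^Y_{\eta_\pm}(y)-m(\xi,\eta_\pm)=2(\xi|\eta_\pm)_y . $$
Here $(\,\cdot\,|\,\cdot\,)_y$ is the Gromov product. Bourdon \cite{B95} showed that $e^{-(\,\cdot\,|\,\cdot\,)_y}$ is a metric on the boundary. In this metric, $\eta_+$ and $\eta_-$ are at distance $1$, so $\xi$ is at distance at least $1/2$ from one of them. Hence $0\le r\le2\log2$.
\end{se}

\begin{se}[Exchanging the two spaces]
Let $x$, $x_\pm$, $t$, $a_\pm$ and $N$ be as in \ref{circ}. Since $Y$ is polyhedral too, we can apply Lemma \ref{conv} with the roles of $X$ and $Y$ exchanged. We give the points $p(x_\pm)$ the weights $1/a_\pm$. The points $x_\pm$ then get weight $1$, and we obtain
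\begin{equation}\label{B}
r(x)\le\log\frac{\|a_-^{-1}p(x_-)+a_+^{-1}p(x_+)\|}{2\cosh t}=\log\frac{N}{2a_-a_+\cosh t}.
\end{equation}
Adding \eqref{A} and \eqref{B} gives $2r(x)\le r(x_-)+r(x_+)$. So $r$ is convex and bounded on every line, and is therefore constant.

Now $N=2e^{-r}\cosh\frac12d(p(x_-),p(x_+))$. Inequality \eqref{A} becomes $d(p(x_-),p(x_+))\le2t$, and \eqref{B} becomes the reverse inequality. Thus $p$ preserves distances, and the observation in \ref{circ} completes the proof. \hfill$\Box$
\end{se}

\section{Proof of Theorem \ref{mmm}}

Now $\kappa=0$. By \ref{len}, the identification of the boundaries is M\"obius, so \ref{D} and Lemma \ref{max} apply. We do not yet know that $D(x,\cdot)$ has a unique minimizer, so we work with the set of all minimizers.

\begin{se}[Convexity]\label{cvx}
We claim that $D$ is convex on $X\times Y$. It is convex in $y$ alone, being a maximum of convex functions. It remains to consider the functions $s\mapsto D(\alpha(s),\omega(vs))$ with $v\ge0$. If one of them is not convex, it acquires a local maximum after adding $\lambda(s)=\varepsilon s^2+As$, for suitable $\varepsilon>0$ and $A\in\R$. At that maximum, \eqref{first} and \eqref{second} give $\varepsilon s^2\le o(s^2)$, which is false. This proves the claim.

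It follows that $r$ is convex. It is bounded, since it is $\Gamma$-invariant, so it is equal to a constant $M\ge0$. For the same reasons, $y\mapsto\min_xD(x,y)$ is constant, and its value is also $M=\min D$. The set $Z=\{D\le M\}$ is closed and convex in $X\times Y$. Its fibres
$$ P(x)=\{y\in Y: D(x,y)=M\} $$
are non-empty, compact and convex, and have diameter at most $2M$.
\end{se}

\begin{se}[An invariant function of lines]\label{inv}
Put
$$ g_\xi(x)=\min_{y\in P(x)}b^Y_\xi(y),\qquad u(x,\xi)=g_\xi(x)-b^X_\xi(x)=\min_{y\in P(x)}h_{x,y}(\xi). $$
Then $|u|\le M$, the value $-M$ is attained, and $u$ is $\Gamma$-invariant. We will show that $u=-M$ everywhere.

The function $g_\xi$ is convex, because $Z$ is convex. On every line, it stays within $M$ of a $1$-Lipschitz function, so it is itself $1$-Lipschitz. Since $u$ is also continuous in $\xi$, it is jointly continuous. On a line $\alpha$ with $\alpha(+\infty)=\xi$, the function $b^X_\xi$ is affine. So $u(\alpha(s),\xi)$ is convex and bounded in $s$, and is therefore a constant $u(\alpha)$.

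Let $\alpha$ and $\alpha'$ be lines in $X$ with $\alpha(+\infty)\neq\alpha'(-\infty)$, and fix $T\in\R$. Taking high powers of suitable elements, we find $\gamma_n\in\Gamma$ with
$$ \gamma_n\alpha'(T)\to\alpha(+\infty),\qquad\gamma_n^{-1}\alpha(0)\to\alpha'(-\infty). $$
Let $\alpha_n$ be a line that passes first through $\alpha(0)$ and then through $\gamma_n\alpha'(T)$. Then $\alpha_n(+\infty)\to\alpha(+\infty)$, so $u(\alpha_n)\to u(\alpha)$. The lines $\gamma_n^{-1}\alpha_n$ pass through $\alpha'(T)$. After shifting parameters, a subsequence converges to a line $\alpha'_T$ that agrees with $\alpha'$ on $(-\infty,T]$. By invariance and continuity, $u(\alpha'_T)=u(\alpha)$. Letting $T\to\infty$ gives $u(\alpha')=u(\alpha)$.

Any two lines can be compared in this way with a third one. So $u$ is constant, and hence equal to $-M$.
\end{se}

\begin{se}[The fibres are points]
Let $y\in P(x)$, and choose $\xi$ with $h_{x,y}(\xi)=M$. By \ref{inv}, there is $y'\in P(x)$ with $h_{x,y'}(\xi)=-M$. Thus every point of $P(x)$ is at distance $2M$ from some point of $P(x)$. Apply this to the midpoint $y$ of two points $y_1,y_2\in P(x)$ at distance $2M$. The $\CAT(0)$ inequality gives
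$$ 4M^2=d(y,y')^2\le\tfrac12d(y_1,y')^2+\tfrac12d(y_2,y')^2-M^2\le3M^2 . $$
Hence $M=0$, and $P(x)$ is a single point $p(x)$. The map $p$ is equivariant, and $b^Y_\xi\circ p=b^X_\xi$ for all $\xi$. By \eqref{dist}, it preserves distances. It is onto, because $\min_xD(x,y)=0$ for all $y$ by \ref{cvx}. \hfill$\Box$
\end{se}

\begin{remark}
Geodesic completeness cannot be dropped in any of the three theorems. Attaching a short segment at each point of an orbit changes neither the lengths nor the cross ratios.
\end{remark}

\begin{remark}
Two natural extensions remain open here. The first is Theorem \ref{mm} with only one of the two spaces polyhedral. The second is to allow cells of variable curvature, which would include the marked length spectrum conjecture for closed negatively curved manifolds. Our argument does not reach this case, since it needs the upper bound of Lemma \ref{flat} in $X$ and the lower bound \eqref{low} in $Y$ to involve the same model function $\beta$.
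\end{remark}

\end{document}
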